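\documentclass[a4paper,10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\la}{\mathsf a}\newcommand{\lb}{\mathsf b}\newcommand{\sub}{\mathsf S}
\newcommand{\M}{\mathbf M}\newcommand{\N}{\mathbf N}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\uD}{\underline D}\newcommand{\m}{\mathfrak m}
\begin{document}

\title{Determining the Spectral Type of Fibonacci Quasicrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The spectral type of a Hamiltonian governs its long-time dynamics. Although spectral measures can be computed in one limit, their type in general cannot, so for a given model it has to be found by other means. We determine it for the separable Fibonacci Hamiltonian on $\mathbb Z^d$, $d\ge2$, the standard product model of a quasicrystal, at all positive couplings. Almost surely, the spectrum is purely absolutely continuous if the dimensions of the one-dimensional spectral measures sum to more than one. Otherwise, including at the threshold, it is almost surely purely singular continuous. We also find the threshold for absolute continuity at every phase. In particular, the square Fibonacci Hamiltonian has purely absolutely continuous spectrum for every sufficiently small coupling and every phase, and its local density of states can then be computed in $L^1$ with error control. The proofs describe the spectral measure of each phase by a matrix cocycle over the trace map, and use the nonlinearity of that map in place of an average over the coupling.
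\end{abstract}

\tableofcontents

\section{Introduction}

A self-adjoint operator splits into pure point, absolutely continuous and singular continuous parts, which correspond to different kinds of quantum motion. Colbrook \cite{Col} showed that spectral measures of a large class of infinite matrices can be computed by a convergent sequence of algorithms. He also proved that no such sequence separates the three parts, even for discrete Schr\"odinger operators. The obstruction persists for smooth potentials \cite{CC}. The last application in \cite{Col} is to a two-dimensional quasicrystal, a setting where, as noted there, spectral theory lags far behind the one-dimensional case.

In one dimension, the Fibonacci Hamiltonian has purely singular continuous spectrum for all couplings and phases \cite{Su89,DL}. Its square and cubic versions are expected to become metallic as the coupling decreases \cite{EL,DEG}. Rigorous work on this transition has concerned the spectrum as a set and the density of states \cite{DGS,DG18}. Neither determines the spectral type. Indeed, the density of states is an average of spectral measures, and an average of singular measures can be absolutely continuous. In this paper we prove that the spectral type does change, and we locate the change exactly.

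\subsection{Summary of the main results}

Let $\phi=(1+\sqrt5)/2$. Let $\Omega\subset\{\la,\lb\}^{\mathbb Z}$ be the subshift of the substitution $\sub:\la\mapsto\la\lb$, $\lb\mapsto\la$, and let $\mathbb P$ be its unique invariant probability measure. For a \emph{coupling} $\lambda>0$ and a \emph{phase} $\omega\in\Omega$, set
\[
(H_{\lambda,\omega}\psi)(n)=\psi(n+1)+\psi(n-1)+\lambda\mathbf 1_{\{\omega_n=\la\}}\psi(n).
\]
This includes all potentials $\lambda\chi_{[1-1/\phi,1)}(n/\phi+\vartheta \bmod 1)$, and $\mathbb P$ corresponds to Lebesgue measure in $\vartheta$. On $l^2(\mathbb Z^d)$ we consider
\[
H_{\boldsymbol\lambda,\boldsymbol\omega}=\sum_{i=1}^d I\otimes\cdots\otimes H_{\lambda_i,\omega_i}\otimes\cdots\otimes I,\qquad \boldsymbol\omega\in(\Omega^d,\mathbb P^d).
\]

\begin{theorem}[Weak coupling]\label{thm:weak}
There is $\lambda_0>0$ such that the square Fibonacci Hamiltonian $(d=2)$ has purely absolutely continuous spectrum for all $\lambda_1,\lambda_2\in(0,\lambda_0)$ and all phases.
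\end{theorem}

This is one end of a complete phase diagram. Let $\mu_{\lambda,\omega}$ be the sum of the spectral measures of $\delta_0$ and $\delta_{-1}$ for $H_{\lambda,\omega}$. Write $\dim\mu$ for the essential infimum of the lower local dimension of $\mu$, and put
\[
D(\lambda)=\text{the almost sure value of }\dim\mu_{\lambda,\omega},\qquad \uD(\lambda)=\inf_{\omega\in\Omega}\dim\mu_{\lambda,\omega}.
\]

\begin{theorem}[Spectral type at every coupling]\label{thm:main}
Let $d\ge2$ and $\lambda_1,\dots,\lambda_d>0$.
\begin{itemize}
\item[(i)] If $\sum_iD(\lambda_i)>1$, then $H_{\boldsymbol\lambda,\boldsymbol\omega}$ has purely absolutely continuous spectrum for almost every $\boldsymbol\omega$. If $\sum_iD(\lambda_i)\le1$, it has purely singular continuous spectrum for almost every $\boldsymbol\omega$.
\item[(ii)] If $\sum_i\uD(\lambda_i)>1$, the spectrum is purely absolutely continuous for every $\boldsymbol\omega$. If $\sum_i\uD(\lambda_i)<1$, it is purely singular continuous for a dense $G_\delta$ set of $\boldsymbol\omega$.
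\item[(iii)] We have $0<\uD\le D<1$, with $\uD(\lambda)\to1$ as $\lambda\to0$ and $D(\lambda)\to0$ as $\lambda\to\infty$.
\end{itemize}
\end{theorem}

Theorem \ref{thm:weak} follows from (ii) and (iii). There are no exceptional couplings, so the isotropic model $\lambda_1=\dots=\lambda_d$ is covered. The estimates behind (ii) are uniform in the phase, which has a computational consequence.

\begin{corollary}[Error control]\label{cor:comp}
Fix couplings with $\sum_i\uD(\lambda_i)>1$, and let $\rho_{\boldsymbol\omega}$ be the density of the spectral measure of $\delta_0$. There is $C$ such that, for all $\boldsymbol\omega$ and $0<\epsilon<1/2$,
\[
\int_{\mathbb R}\Big|\rho_{\boldsymbol\omega}(E)-\frac1\pi\operatorname{Im}\big\langle(H_{\boldsymbol\lambda,\boldsymbol\omega}-E-i\epsilon)^{-1}\delta_0,\delta_0\big\rangle\Big|\,dE\le\frac{C}{\log(1/\epsilon)}.
\]
Hence $\rho_{\boldsymbol\omega}$ can be computed to any prescribed $L^1$ accuracy from finitely many matrix entries. In the notation of \cite{Col}, the problem lies in $\Delta_1^A$.
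\end{corollary}

The constants $C$ and $\lambda_0$ are not made explicit.

\subsection{Open problems}
\begin{itemize}
\item \textbf{The two thresholds.} We do not decide whether $\uD<D$, nor the case of equality in Theorem \ref{thm:main}(ii). If $\sum\uD(\lambda_i)<1<\sum D(\lambda_i)$, then the almost sure and generic spectral types differ.
\item \textbf{Monotonicity.} If $D$ is decreasing, the isotropic model has a single critical coupling in each dimension.
\item \textbf{Non-separable models.} Our proof uses the product structure and does not apply to the Penrose Laplacian.
\end{itemize}

\subsection{A motivating example}

Let $\mu$ be the middle-thirds Cantor measure. Although $2\dim\mu>1$, the measure $\mu*\mu$ is singular. The cause is a resonance: all pieces of $\mu$ have lengths $3^{-k}$. By Marstrand's theorem, dilating one factor by almost any number restores absolute continuity.

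We have no dilation at our disposal. Instead, we show that the pieces of a Fibonacci spectral measure supply one themselves. The shape of a piece at depth $k$ is almost determined by the last symbols of its code, up to three real coefficients. The first symbols spread its length out, to relative precision $k^{-K}$ for any $K$. This is enough to apply Marstrand's argument on each dyadic frequency range with a summable error.

\subsection{Functional analytic setup}

Until \S\ref{sec:weak}, constants $C,c>0$ and $\theta\in(0,1)$ may depend on $\lambda$ and change from line to line. They do not depend on phases or words unless we say so. The symbol $\asymp$ means comparability up to such constants, in the sense of quadratic forms for symmetric matrices. For measures, $\|\cdot\|$ is the total variation norm.

For a sequence $\psi$, put $\Psi(n)=(\psi(n),\psi(n-1))^T$. The transfer matrix $\mathcal M(n,n')$ sends $\Psi(n')$ to $\Psi(n)$ for solutions of $H_{\lambda,\omega}\psi=E\psi$. Let $\M=\M_\omega$ be the real $2\times2$ matrix spectral measure of the cyclic pair $(\delta_0,\delta_{-1})$, so that $\mu=\mu_{\lambda,\omega}=\tr\M$. The matrix spectral measure of $(\delta_n,\delta_{n-1})$ is
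\begin{equation}\label{eq:cov}
\mathcal M(n,0)\,\M(dE)\,\mathcal M(n,0)^T .
\end{equation}
The density of states is $\nu=\int(\M_\omega)_{11}\,d\mathbb P$. Its support is the spectrum $\Sigma$, which does not depend on $\omega$.

The spectral measure of a site of $\mathbb Z^d$ for $H_{\boldsymbol\lambda,\boldsymbol\omega}$ is the convolution of those of its coordinates. It is therefore absolutely continuous with respect to $\mu_{\lambda_1,\omega_1}*\dots*\mu_{\lambda_d,\omega_d}$.

\subsection{Connections with previous work}

The closest result is due to Damanik, Gorodetski and Solomyak \cite{DGS}. They proved that the density of states of the square model is absolutely continuous for almost every pair of small couplings. With \cite{DGY}, this extends to almost every pair for which $\dim\nu_{\lambda_1}+\dim\nu_{\lambda_2}>1$; see \cite{DG18}. Questions about the individual spectral measures and the separable models are collected in \cite[\S8]{DEG}. Algorithms for the size of such spectra are developed in \cite{CEF}.

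Leclerc \cite{Le} proved Fourier decay of $\nu$ at weak coupling, building on \cite{TZ}. We take from his work the idea of detecting the nonlinearity of the trace map by the Anosov cocycle, or first Birkhoff invariant, of its period-two orbit. The use of temporal distances to produce cancellation goes back to Chernov \cite{Ch} and Dolgopyat \cite{Do}.

Algom, Rodriguez Hertz and Wang \cite{ARW} and Jin and Sahlsten \cite{JS} prove absolute continuity of convolutions and projections of self-conformal or self-similar measures by summing $L^1$ norms of Littlewood--Paley pieces. Our \S\ref{sec:ac} follows the same strategy, and spectral measures are suggested as a possible application in \cite{JS}. The measures treated here are not self-conformal: their weights are norms of matrix products that change with the phase at every scale.

These weights resemble Kusuoka's measures \cite{Ku}. We also use holonomies of fibre-bunched cocycles \cite{BV}, the variation of constants argument of Jitomirskaya and Last \cite{JL}, and a construction of Gibbs measures from \cite{FL}.

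\subsection{Organisation of the paper}

Known facts about the trace map are collected in \S\ref{sec:prelim}. We describe the spectral measures in \S\ref{sec:local} and the distribution of their scales in \S\ref{sec:scales}. A criterion for absolute continuity is proved in \S\ref{sec:ac}. Parts (i) and (ii) of Theorem \ref{thm:main} are proved in \S\ref{sec:thresholds}, and part (iii) in \S\ref{sec:weak}. Appendix \ref{app} evaluates the Birkhoff invariant.

\section{Preliminary Results}\label{sec:prelim}

\subsection{Tiles and addresses}

Each $\omega\in\Omega$ is, in a unique way, a shifted image under $\sub^k$ of an element of $\Omega$ \cite{DL}. This cuts $\mathbb Z$ into \emph{tiles of level $k$}, carrying the word $\sub^k\la$ (type $\la$) or $\sub^k\lb$ (type $\lb$). Let $t_k$ be the type and $n_k$ the left end of the tile containing $0$. Both are locally constant in $\omega$.

We call $t=(t_k)_{k\ge0}$ the \emph{address} of $\omega$. The addresses are the sequences not containing $\lb\lb$. We have $n_k=n_{k+1}$ if $t_k=\la$, and $n_k=n_{k+1}+|\sub^k\la|$ if $t_k=\lb$. Any admissible string of $n$ consecutive digits has probability $\asymp\phi^{-n}$. Almost surely the tiles containing $0$ exhaust $\mathbb Z$, and then $t$ determines $\omega$.

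For a word $v$ in $\la,\lb$, let $v(A,B)$ be the product obtained by substituting matrices $A,B$ for the letters and reversing the order. The transfer matrices across tiles of level $k$ are given by
\[
A_0=\begin{pmatrix}E-\lambda&-1\\1&0\end{pmatrix},\quad B_0=\begin{pmatrix}E&-1\\1&0\end{pmatrix},\quad A_{k+1}=B_kA_k,\quad B_{k+1}=A_k .
\]

\subsection{The trace map}

The trace coordinates $p_k(E)=\frac12(\tr B_kA_k,\tr A_k,\tr B_k)$ satisfy $p_{k+1}=Tp_k$, where $T(x,y,z)=(2xy-z,x,y)$. They lie on the invariant surface
\[
\mathcal S_\lambda=\{x^2+y^2+z^2-2xyz=1+\lambda^2/4\},
\]
on which $T$ preserves an analytic area form up to sign. Let $\Lambda\subset\mathcal S_\lambda$ be the set of points with bounded orbit. The following facts hold for every $\lambda>0$.
\begin{itemize}
\item $\Lambda$ is a locally maximal, topologically mixing, hyperbolic Cantor set of entropy $\log\phi$ \cite{Cas,DG09,Can}.
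\item $E\in\Sigma$ if and only if $p_0(E)\in W^s(\Lambda)$. In that case the coordinates of $p_k(E)$ are bounded by $1+\lambda/2$ \cite{Su87,Can}.
\item The curve $p_0$ is transverse to $W^s(\Lambda)$, and $\Sigma$ is a dynamically defined Cantor set with $\dim_H\Sigma<1$ \cite{DGY}.
\item $\nu$ is the projection along stable manifolds of the measure of maximal entropy, restricted to a Markov rectangle and normalised \cite{DG12,DGY}.
\end{itemize}

Choose a Markov partition into small rectangles contained in disjoint boxes. Let $(X,\sigma)$ be the resulting one-sided mixing subshift of finite type. Let $\mathcal K$ be the compact, forward invariant union of the local stable leaves of $\Lambda$ in these boxes. Each point of $\mathcal K$ has an itinerary in $X$. All words are understood to be admissible. We write $x|_n$ for the prefix of length $n$, $x\wedge x'$ for the longest common prefix, and $[w]$ for a cylinder.

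Put $\Phi=\log\|DT|_{E^u}\|$ on $\Lambda$. For a word $w$, let $J(w)$ be the supremum of $\exp\sum_{j<|w|}\Phi(T^jp)$ over the $p\in\Lambda$ whose itinerary starts with $w$. Let $\mathcal W(R)$ be the family of words at which $J$ first reaches $R$. Their cylinders partition $X$, and $J\asymp R$ on $\mathcal W(R)$.

The standard theory of surface horseshoes \cite[Ch.~4 and App.~1]{PT} turns the facts above into the following statements.
\begin{itemize}
\item[(C1)] We have $cJ(w)J(w')\le J(ww')\le J(w)J(w')$ and $\sum_{|w|=n}J(w)^{-1}\le C\theta^n$. By area preservation, $|T^np-T^np'|\asymp|p-p'|/J(x|_n)$ if $p,p'\in\mathcal K$ have the same itinerary $x$. Points of one local unstable leaf with itineraries $x,x'$ are at distance $\asymp1/J(x\wedge x')$. The local unstable leaves have uniformly bounded derivatives of each order, and their tangent lines form a Lipschitz field.
\item[(C2)] For some $k_0\ge2$, the set $\Sigma$ splits into finitely many clopen \emph{pieces}, each mapped homeomorphically onto a one-letter cylinder by the itinerary of $p_{k_0}(E)$.
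\end{itemize}
From now on we count levels from $k_0$, so that $p_k,t_k,n_k,A_k,B_k$ refer to level $k_0+k$. We work on one piece at a time and write $E(x)$ for the energy with itinerary $x$. Measures on the piece are regarded as measures on $X$, and $\mu(w\,\cdot)$ is the image of $\mu|_{[w]}$ under $\sigma^{|w|}$. Fix a continuation $x^*$ of each word $w$, depending only on its last letter, and put $E_w=E(wx^*)$.
\begin{itemize}
\item[(C3)] We have $|\partial_Ep_k(E(x))|\asymp J(x|_k)$ and $|E(x)-E(x')|\asymp1/J(x\wedge x')$. For $j\le|x\wedge x'|$, also $|p_j(E(x))-p_j(E(x'))|\le CJ(x|_j)/J(x\wedge x')$.
\item[(C4)] There are H\"older functions $\tau>0$ and $\tau_*$ on $X$, with $\tau$ cohomologous to $\Phi$ on the two-sided shift, with the following property. Put
\[
r_w=\exp\Big(\tau_*(wx^*)-\sum_{j<|w|}\tau(\sigma^j(wx^*))\Big)\asymp\frac1{J(w)},\qquad\gamma_w(x)=\frac{E(wx)-E_w}{r_w}.
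\]
Then $\gamma_w=\pm\gamma_{w'}+O(\theta^L)$ whenever $w,w'$ share their last $L\ge1$ letters.
\item[(C5)] The measure $\nu(w\,\cdot)$ depends only on the length and the last letter of $w$.
\end{itemize}
Here (C4) is bounded distortion for the $C^{1+c}$ expanding map induced on transversals, and (C5) is the form of the Parry measure.

\section{Local Structure of the Spectral Measures}\label{sec:local}

\subsection{A positive cocycle}

A pair $(A,B)\in SL_2(\mathbb R)^2$ with trace coordinates in $\mathcal S_\lambda$ has $\det(AB-BA)=-\lambda^2\ne0$. We use some classical facts about such pairs \cite{Go}. The matrices $I,A,B,AB$ are a basis of the $2\times2$ matrices. Every point of $\mathcal S_\lambda$ comes from a real pair. The trace coordinates are a submersion at these pairs, with fibres the $GL_2(\mathbb R)$ conjugacy classes. Conjugating matrices are unique up to scalars.

Choose a smooth section $p\mapsto(A(p),B(p))$ on each box. Define matrices of determinant $\pm1$ by
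\[
(B(p)A(p),A(p))=G(p)\,(A(Tp),B(Tp))\,G(p)^{-1},\qquad(A_k,B_k)=G_k\,(A(p_k),B(p_k))\,G_k^{-1}.
\]
We choose the signs so that $G$ and $G_0$ are Lipschitz and $G_{k+1}=G_kG(p_k)$. Set
\[
W^\la=G,\qquad W^\lb=AG,\qquad W_{t,n}(p)=W^{t_0}(p)W^{t_1}(Tp)\cdots W^{t_{n-1}}(T^{n-1}p).
\]
Then $Y_k=\mathcal M(0,n_k)G_k$ satisfies $Y_k=Y_0W_{t,k}(p_0)$. Moreover,
\begin{equation}\label{eq:prefix}
W_{t,n}(p)=v(A(p),B(p))\,G(p)G(Tp)\cdots G(T^{n-1}p).
\end{equation}
As $t_0\dots t_n$ runs over the strings with $t_0=\iota$ and $t_n=\iota'$, the word $v$ here runs over all words such that $v\iota$ is a prefix of $\sub^n\iota'$.

\begin{lemma}\label{lem:span}
For $n\ge6$, $p\in\mathcal K$ and letters $\iota,\iota'$, the matrices $W_{t,n}(p)$ with $t_0=\iota$ and $t_n=\iota'$ span the $2\times2$ matrices.
\end{lemma}
\begin{proof}
For any pair with trace coordinates in $\mathcal S_\lambda$, the words $v'\in\{\emptyset,\la,\la\lb,\la\lb\la\}$ give the basis $I,A,BA,A(BA)$. In \eqref{eq:prefix}, take $v=\sub v'$ if $\iota=\la$, and $v=(\sub^2v')\la$ if $\iota=\lb$.
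\end{proof}

Let $\mathcal L_p$ act on pairs $q=(q^\la,q^\lb)$ of positive semidefinite matrices by $(\mathcal L_pq)^\iota=\sum_{\iota'}W^\iota q^{\iota'}(W^\iota)^T$, summing over $\iota\iota'\neq\lb\lb$. By Lemma \ref{lem:span} and compactness, six consecutive maps send all non-zero pairs into a subcone of bounded diameter in Hilbert's projective metric. By Birkhoff's contraction theorem, the image of the cone under $\mathcal L_p\cdots\mathcal L_{T^{n-1}p}$ shrinks exponentially fast to a ray.

The generator $q(p)$ of this ray with total trace one is uniformly positive definite. It is H\"older on $\mathcal K$, being within $C\theta^n$ of a $C^n$-Lipschitz function for each $n$. Thus there is a H\"older function $\kappa$ such that $V^\iota=e^{-\kappa/2}W^\iota$ satisfies
\begin{equation}\label{eq:q}
q^\iota(p)=\sum_{\iota'}V^\iota(p)\,q^{\iota'}(Tp)\,V^\iota(p)^T .
\end{equation}
Define $V_{t,n}$ in the same way as $W_{t,n}$.

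To connect this with the operator, integrate $\M_\omega$ against $\mathbb P$ over the event that a tile of level $k$ and type $\iota$ starts at $0$. Write the result as $Q_k^\iota(E)\,\nu(dE)$.

\begin{lemma}\label{lem:Q}
There is a positive H\"older function $\beta_0(E)$ such that the following hold, with $E=E(x)$ and $\beta_k=\beta_0\exp(-\sum_{j<k}\kappa(p_j))$.
\begin{itemize}
\item[(i)] $Q_k^\iota=\beta_kG_kq^\iota(p_k)G_k^T$ for $\nu$-almost every $E$.
\item[(ii)] $\beta_k\asymp1/J(x|_k)$.
\item[(iii)] For every solution $\psi$ at energy $E$ and every tile of level $k$ with left end $n$,
\[
\textstyle\sum_{\rm tile}|\psi|^2\asymp J(x|_k)\,\|G_k^{-1}\Psi(n)\|^2 .
\]
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{eq:cov} and shift invariance, $Q_k^\la=Q_{k+1}^\la+Q_{k+1}^\lb$ and $Q_k^\lb=A_kQ_{k+1}^\la A_k^T$. Let $\Gamma_k^\iota$ be the matrix of the form $\Psi(n)\mapsto\sum_{\rm tile}|\psi|^2$ for a tile of type $\iota$. Each tile has one predecessor, and each site lies in one tile. These two facts give
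\begin{equation}\label{eq:cycle}
Q_k^\la+Q_k^\lb=A_kQ_k^\la A_k^T+B_kQ_k^\lb B_k^T,\qquad\tr(Q_k^\la\Gamma_k^\la)+\tr(Q_k^\lb\Gamma_k^\lb)=1 .
\end{equation}
The recursion says that $\mathcal L_{p_k}$ maps $G_{k+1}^{-1}Q_{k+1}G_{k+1}^{-T}$ to the non-zero pair $G_k^{-1}Q_kG_k^{-T}$. So this pair is a multiple of $q(p_k)$. The second identity in \eqref{eq:cycle} determines $\beta_0$ and shows that it is H\"older. This proves (i). We use (i) to define $Q_k$ at all energies of the piece, and \eqref{eq:cycle} persists by continuity.

The matrices $\widetilde\Gamma_k^\iota=G_k^T\Gamma_k^\iota G_k$ obey the adjoint recursion $\widetilde\Gamma_{k+1}^{\iota'}=\sum_\iota(W^\iota)^T\widetilde\Gamma_k^\iota W^\iota$. By Lemma \ref{lem:span}, both are comparable to the same multiple of $I$. (For $k<6$, use that tiles have at least two sites.) Then \eqref{eq:cycle} gives $\widetilde\Gamma_k^\iota\asymp\beta_k^{-1}I$. By (C3), it remains to prove $\beta_k|\partial_Ep_k|\asymp1$.

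Let $\mathcal J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Differentiating the product of one-step matrices gives $\Gamma_k^\la=\mathcal JA_k^{-1}\partial_EA_k$, and similarly for $\lb$. Put $(\dot A,\dot B)=G_k^{-1}(\partial_EA_k,\partial_EB_k)G_k$. This is a tangent vector at $(A,B)=(A(p_k),B(p_k))$ lying over $\partial_Ep_k$, and
\[
(\mathcal JA^{-1}\dot A,\ \mathcal JB^{-1}\dot B)=(\det G_k)\,(\widetilde\Gamma_k^\la,\widetilde\Gamma_k^\lb).
\]
Hence $|\partial_Ep_k|\le C/\beta_k$. For the converse, consider the functional
\[
\Theta(\dot A,\dot B)=\tr(q^\la\mathcal JA^{-1}\dot A)+\tr(q^\lb\mathcal JB^{-1}\dot B).
\]
If $\dot A=ZA-AZ$, then $\mathcal JA^{-1}\dot A=A^T\mathcal JZA-\mathcal JZ$. So the first identity in \eqref{eq:cycle} shows that $\Theta$ vanishes on infinitesimal conjugations. It therefore factors, with bounded norm, through the derivative of the trace coordinates. The second identity now gives $\beta_k^{-1}=|\Theta(\dot A,\dot B)|\le C|\partial_Ep_k|$.
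\end{proof}

Set $P_k=\beta_k^{1/2}Y_k=P_0V_{t,k}(p_0)$ and $P_w=P_{|w|}(E_w)$.

\begin{lemma}[Distortion]\label{lem:dist}
The following hold uniformly in $t$.
\begin{itemize}
\item[(i)] If $p\in\mathcal K$ has itinerary $x$, then $|\det V_{t,n}(p)|\asymp1/J(x|_n)$ and $\|V_{t,n}(p)\|^2\le C\theta^n$.
\item[(ii)] If $p,p'\in\mathcal K$ have the same itinerary, then $V_{t,n}(p')V_{t,n}(p)^{-1}=I+O(|p-p'|^c)$. This matrix converges uniformly as $n\to\infty$.
\item[(iii)] The matrices $U_w(x)=P_w^{-1}P_{|w|}(E(wx))$ and their inverses are bounded. If $w,w'$ have equal length and share their last $L\ge1$ letters, then $U_w-U_{w'}=O(\theta^L)$.
\end{itemize}
\end{lemma}
\begin{proof}
Up to $O(1)$, a Birkhoff sum of $\kappa$ depends only on the corresponding word. Every word occurs in the itinerary of some energy, so Lemma \ref{lem:Q}(ii) gives the determinant. Next, iterate \eqref{eq:q} twice and conjugate by $q^\iota(p)^{-1/2}$. This writes $I$ as a sum of at least two terms $FF^T$, where $F=q^{t_0}(p)^{-1/2}V_{t,2}(p)q^{t_2}(T^2p)^{1/2}$. Each $F$ has bounded inverse, so each has norm at most $1-c$. Multiplying proves (i).

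In particular,
\begin{equation}\label{eq:bunch}
\|W_{t,n}(p)\|\,\|W_{t,n}(p)^{-1}\|\le C\theta^nJ(x|_n).
\end{equation}
In (ii), passing from $n$ to $n+1$ multiplies the matrix on the right by a scalar $1+O(\theta^n|p-p'|^c)$ and by
\[
W_{t,n}(p)\big(I+O(|T^np-T^np'|)\big)W_{t,n}(p)^{-1}=I+O(\theta^n|p-p'|).
\]
Here we used (C1) and \eqref{eq:bunch}. This proves (ii).

For (iii), form $U_w$ by starting from the last factors of both products and adding earlier factors one at a time, ending with $P_0$. By (C3) and \eqref{eq:bunch}, the $l$th step multiplies by an invertible matrix $I+O(\theta^l)$ with bounded inverse. So $U_w^{\pm1}$ are bounded, and keeping only the last $l$ factors costs $O(\theta^l)$. For $l\le L$, the truncations for $w$ and $w'$ differ by $O(C^l\theta^{L-l})$. Take $l$ to be a small multiple of $L$.
\end{proof}

Define the weight
\[
u(w,t)=\sup\{\|V_{t,|w|}(p)\|^2:\ p\in\mathcal K\text{ has itinerary in }[w]\}.
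\]
It is a function $u(z)$ of a word $z$ in the product $Z$ of $X$ and the shift of addresses. The supremum is comparable to each of its terms. This follows from Lemma \ref{lem:dist}(ii) and the proof of (iii), applied along an unstable leaf. We record three properties.
\begin{itemize}
\item[(U1)] $u(zz')\le u(z)u(z')$ and $u(z)\le C\theta^{|z|}$. Adding a letter at either end changes $u$ by a bounded factor.
\item[(U2)] For each $w$, the sum of $u(w,t)$ over the strings $t$ of length $|w|$ is $\asymp1$.
\item[(U3)] There is $L_0$ such that any $z,z'$ have a connecting word $v$ of length $L_0$ with $u(zvz')\ge c\,u(z)u(z')$.
\end{itemize}
Property (U2) follows from \eqref{eq:q}. For (U3), choose the $X$-component of $v$ by mixing. Then choose its address component, starting with $\la$, by Lemma \ref{lem:span} and compactness.

\subsection{Spectral measures at every phase}

\begin{theorem}\label{thm:local}
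Let $\omega\in\Omega$ have address $t$, and put $\N_w=P_w^{-1}\M(w\,\cdot)P_w^{-T}$.
\begin{itemize}
\item[(i)] $\N_w(X)\asymp I$. Consequently $\mu[w]\asymp u(w,t)$ and $\tr\N_w[v]\asymp u(v,\sigma^{|w|}t)$.
\item[(ii)] If $w,w'$ have equal length and share their last $L\geq1$ letters, then $\|\N_w-\N_{w'}\|\le C\theta^L$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $k=|w|$ and $E=E_w=E(x)$. Put $J_j=J(x|_j)$. Let $I_j$ be the set of energies in $[x|_j]$, with $I_0=\Sigma$. For $\eta\in\mathbb R^2$, let $\mu_\eta=\eta^T\M\eta$ be the spectral measure of $\delta_\eta=\eta_1\delta_0+\eta_2\delta_{-1}$. Set $b_j=J_j\|Y_j(E)^T\eta\|^2$. For (i), we must show $\mu_\eta(I_k)\asymp b_k/J_k^2$. The two consequences then follow from Lemma \ref{lem:dist}.

\textbf{Step 1: variation of constants.} Consider the tile of level $j$ containing $0$ and its two neighbours. On each of the three, Lemma \ref{lem:Q}(iii) gives
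\begin{equation}\label{eq:tile}
\textstyle\sum_{\rm tile}|\psi|^2\asymp J_j\|Y_j^{-1}\Psi(0)\|^2
\end{equation}
for all solutions at energy $E$. So the sum of $\|\mathcal M(n,0)Y_j\|^2$ over these tiles is $O(J_j)$. Since $|\det Y_j|=1$, we have $\|\mathcal M(n,n')\|\le\|\mathcal M(n,0)Y_j\|\,\|\mathcal M(n',0)Y_j\|$. Hence the variation of constants kernel has Hilbert--Schmidt norm $O(J_j)$ on these tiles.

Thus, if $(H-E)f=g$ and $\psi$ is the solution agreeing with $f$ at $0$ and $-1$, then $\|f-\psi\|\le CJ_j\|g\|$ on the three tiles. The bound on $n\ge0$ uses only the equation on $n\ge0$, and likewise for $n<0$.

\textbf{Step 2: upper bound.} Let $f$ be a unit vector in the spectral subspace of $I_j$. Then $\|(H-E)f\|\le C/J_j$. Step 1 and \eqref{eq:tile} give $\|Y_j^{-1}\Psi(0)\|^2\le C/J_j$, so $|\langle f,\delta_\eta\rangle|^2\le Cb_j/J_j^2$. Taking the supremum over $f$ gives $\mu_\eta(I_j)\le Cb_j/J_j^2$.

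\textbf{Step 3: lower bound.} Let $l>k$, $f=(H-E-i/J_l)^{-1}\delta_\eta$ and $F=(f(0),f(-1))^T$. On $n\ge0$, the sequence $f$ agrees with the solution of $(H-E)\tilde f=if/J_l$ having initial data $F-\eta_1e_2$. On $n<0$, the same holds with data $F-\eta_2e_1$.

Apply Step 1 at level $l$ to the right and left neighbouring tiles respectively. Both data vectors, multiplied by $Y_l^{-1}$, have squared norm at most $C\|f\|^2/J_l$. Their difference is $\pm\mathcal J\eta$, and $\|Y_l^{-1}\mathcal J\eta\|=\|Y_l^T\eta\|$. Using (C3) and Step 2 on the sets $I_j\setminus I_{j+1}$, we obtain
\[
c\,b_l\le\|f\|^2=\int\frac{d\mu_\eta(E')}{(E'-E)^2+J_l^{-2}}\le C\sum_{j<k}b_j+J_l^2\mu_\eta(I_k).
\]
By \eqref{eq:bunch}, $b_j\le C\theta^{l-j}b_l$. If $l-k$ is a large constant, the sum is absorbed on the left. This gives $\mu_\eta(I_k)\ge cb_k/J_k^2$.

\textbf{Step 4: proof of (ii).} Condition on the type and position of the tile of level $n$ containing $0$, an event of probability $\pi_n$. By Lemma \ref{lem:Q}(i) and \eqref{eq:cov}, the conditional expectation of $\M$ is
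\[
\pi_n^{-1}P_n(E)\,q^{t_n}(p_n(E))\,P_n(E)^T\,\nu(dE).
\]
By martingale convergence, this tends weakly to $\M$ for almost every $\omega$. Compare it at $E(wx)$ and $E(w'x)$. The measures $\nu(w\,\cdot)$ and $\nu(w'\,\cdot)$ agree by (C5). The two values of $q^{t_n}$ agree as forms up to a factor $1+o(1)$, uniformly. Passing to the limit with Lemma \ref{lem:dist}(ii) gives
\begin{equation}\label{eq:hol}
\N_{w'}(dx)=F(x)\N_w(dx)F(x)^T,\qquad F=U_{w'}\Big(\lim_{n\to\infty}V_{\sigma^kt,n}(p')V_{\sigma^kt,n}(p)^{-1}\Big)U_w^{-1},
\end{equation}
where $p=p_k(E(wx))$ and $p'=p_k(E(w'x))$.

The matrix $F$ is jointly continuous in $(x,\omega)$, the measure $\M_\omega$ is weakly continuous in $\omega$, and cylinders are clopen in $\Sigma$. Since $\mathbb P$ has full support, \eqref{eq:hol} holds for every $\omega$. Finally $|p-p'|\le C\theta^L$, so $F=I+O(\theta^L)$ by Lemma \ref{lem:dist}.
\end{proof}

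Any word can be reached from the first letter of a piece in a fixed number of steps. So (U1) and Theorem \ref{thm:local}(i) give a fourth property.
\begin{itemize}
\item[(U4)] For every $t$, we have $\sum_wu(w,t)\le C$ over any family of words with disjoint cylinders.
\end{itemize}

Write $\mu(\cdot\,|w)=\mu(w\,\cdot)/\mu[w]$ for the conditional law of the remaining letters.

\begin{corollary}\label{cor:cond}
For every phase the following hold.
\begin{itemize}
\item[(i)] $\mu([v]\,|w)\ge c^{|v|}$.
\item[(ii)] There is a constant $N_0$ such that the words of each length split into at most $N_0$ classes. Within a class the last letters agree and $\|\mu(\cdot\,|w)-\mu(\cdot\,|w')\|\le1$.
\item[(iii)] There are probability measures $\pi_{j,v}$ such that, for every $w$ of length $j$,
\[
\textstyle\sum_{|v|=L}\mu([v]\,|w)\,\|\mu(\cdot\,|wv)-\pi_{j,v}\|\le C\theta^L .
\]
\end{itemize}
\end{corollary}
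\begin{proof}
Part (i) follows from (U1). For (ii), note that $\mu(w\,\cdot)=\tr(P_w^TP_w\N_w)$. Classify $w$ by a suffix of fixed large length and by the position of $P_w^TP_w/\|P_w\|^2$ in a fixed fine grid. Then apply Theorem \ref{thm:local}.

For (iii), fix $p\in\mathcal K$ with itinerary $vx^*$. Let $s_1\ge s_2$ be the singular values of $V=V_{\sigma^jt,L}(p)$, and let $\eta$ be its leading right singular vector. By Lemma \ref{lem:dist}, $P_{wv}=FV$ with $\|F\|^2\le C\mu[w]$, and $s_1s_2\asymp1/J(v)$. Hence $P_{wv}^TP_{wv}$ is within $C\mu[w]/J(v)$ of a non-negative multiple of $\eta\eta^T$.

Let $\pi_{j,v}$ be the normalisation of $\eta^T\N_{w_0v}\eta$, for one $w_0$ of length $j$. By Theorem \ref{thm:local}(ii), $\mu(wv\,\cdot)$ is within $C\mu[w]/J(v)+C\theta^L\mu[wv]$ of a multiple of $\pi_{j,v}$. Taking that multiple to be $\mu[wv]$ at most doubles the error. Now sum over $v$ using (C1).
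\end{proof}

\section{Distribution of Scales}\label{sec:scales}

The main theorem of this section replaces an average over the coupling.

\begin{theorem}\label{thm:scales}
For every $K$ there is $C_K$ such that, for every phase, every word $v$, every $n\ge1$ and every interval $I$ with $|I|\ge n^{-K}$,
\[
\sum_{|w|=n,\ \log r_{wv}\in I}\mu[w]\le C_K\,n\,|I| .
\]
\end{theorem}

\subsection{The temporal distance}

Let $p(y,x)\in\Lambda$ be the point with left-infinite past $y$ and future $x$. When all four concatenations are admissible, put
\[
\Delta(y,y';x,x')=\sum_{j\in\mathbb Z}\big[\Phi(T^jp(y,x))-\Phi(T^jp(y',x))-\Phi(T^jp(y,x'))+\Phi(T^jp(y',x'))\big].
\]
The series converges absolutely and is additive in the pair of futures. It is unchanged if we move the origin of time, or replace $\Phi$ by $\tau$.

\begin{lemma}\label{lem:upper}
If $y,y'$ both end in $v$ and $x,x'$ both start with $v'$, then $|\Delta|\le C(1+|vv'|)/J(vv')$.
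\end{lemma}
\begin{proof}
Put the origin of time at the start of $vv'$. Let $n=|vv'|$ and $J_j=J((vv')|_j)$. For $0\le j\le n$, the four points form a rectangle with stable sides $O(1/J_j)$ and unstable sides $O(J_j/J_n)$. Outside this range, one pair of sides decays exponentially from size $O(1/J_n)$. Since $\Phi$ is Lipschitz, those terms sum to $O(1/J_n)$.

Lift each point $p$ to $(p,E^u_p)$ in the projectivised tangent bundle. The lift is Lipschitz, and $\Phi$ is the restriction of a smooth function there. The lifted set is hyperbolic for the induced map $\widehat T$, because the fibre direction is contracted.

Let $d_j$ be the alternating sum of the four lifted points at time $j$, in a chart centred at the first. It is bounded by twice the length of either pair of sides. So $d_0,d_n=O(1/J_n)$, and Taylor's formula gives $d_{j+1}=D\widehat T\,d_j+O(1/J_n)$. Solve for the stable component forwards from $0$ and for the unstable component backwards from $n$. This gives $d_j=O(1/J_n)$ throughout. By Taylor's formula again, each remaining term of $\Delta$ is $O(1/J_n)$.
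\end{proof}

By Appendix \ref{append:name}, $\Lambda$ contains a point of period two near which, in analytic coordinates,
\begin{equation}\label{eq:normal}
T^2(\xi,\eta)=(\xi e^{\ell(\xi\eta)},\eta e^{-\ell(\xi\eta)}),\qquad\varrho=e^{\ell(0)}>1,\qquad\ell'(0)\ne0 .
\end{equation}
Let $o^\infty$ be its itinerary, with $|o|=2$. Fix a word $h$ such that $oho$ is admissible and $ho^\infty\ne o^\infty$. Given integers $M,N$, define words of equal length by
\[
x^i=o^{iN}h\,o^{(M+2-i)N},\qquad1\le i\le M .
\]

\begin{lemma}\label{lem:lower}
Fix $r\ge1$ and $M\ge r+2$, and let $N$ be sufficiently large. Let $y\ne y'$ be pasts that can be followed by $o$, whose longest common suffix $v$ satisfies $J(v)\le\varrho^{Nr(r+1)/2}$. Then among any $r+2$ indices there are two, $i$ and $i'$, such that
\[
|\Delta(y,y';x^ix,x^{i'}x)|\ge\varrho^{-(M+1)N}/J(v)\qquad\text{for every continuation }x .
\]
\end{lemma}

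\begin{proof}
Constants may depend on $r$ and $M$, and $o(1)$ refers to $N\to\infty$.

\textbf{Step 1: an expansion.} Move the origin of time forwards by a fixed number of copies of $o$. The two unstable leaves then lie in the chart \eqref{eq:normal} as graphs $\eta=g(\xi)$ and $\eta=\tilde g(\xi)$. Put $s=g(0)-\tilde g(0)$. By (C1), $|s|\asymp1/J(v)$. The Lipschitz property of the tangent lines and Gronwall's inequality give
\[
g(\xi)-\tilde g(\xi)=s(1+O(\xi)),\qquad g'(\xi)-\tilde g'(\xi)=O(s).
\]

Let $\xi=\xi_i$ and $\tilde\xi$ be the first coordinates of the points with future $x^io^\infty$ on the two leaves. After $n=iN-O(1)$ iterates of $T^2$, both points are still in the chart. Their first coordinates then have size $\asymp1$ and differ by $O(s\varrho^{-n})$. In particular $|\xi_i|\asymp\varrho^{-iN}$.

Put $e=\xi g(\xi)$ and $\tilde e=\tilde\xi\tilde g(\tilde\xi)$. Comparing the final coordinates gives $\log(\xi/\tilde\xi)=O(|s\xi|+n|e-\tilde e|)$. Also $|e-\tilde e|\le C(|\xi-\tilde\xi|+|s\xi|)$. Since $n\xi\to0$, it follows that
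\[
\xi-\tilde\xi=O(ns\xi^2),\qquad e-\tilde e=s\xi(1+o(1)).
\]
Along the first leaf, the logarithm of the derivative of the final coordinate $\xi\exp(n\ell(e))$ is
\[
n\ell(e)+\log\big(1+n\ell'(e)(e+\xi^2g'(\xi))\big).
\]
The difference of these expressions for the two leaves is therefore $2\ell'(0)ns\xi(1+o(1))$. For the future $o^\infty$, where $\xi=\tilde\xi=0$, the difference is zero.

Now split the series for $\Delta_i=\Delta(y,y';x^io^\infty,o^\infty)$ at the times $0$ and $2n$. The terms after time $2n$ sum to $O(s\xi)$. The middle terms give the difference just computed, plus terms at both ends that convert between arclength and $\xi$. The conversion at time $2n$ contributes $O(s\xi)$.

The conversion at time $0$ and the terms at negative times contribute $\Psi(\xi)-\widetilde\Psi(\tilde\xi)$, where both functions vanish at $0$. They have uniformly bounded derivatives of each order, because $T^{-1}$ contracts the unstable leaves. With $Q(\xi)=(\Psi(\xi)-\widetilde\Psi(\xi))/\xi$, we obtain
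\begin{equation}\label{eq:exp}
\Delta_i/\xi_i=Q(\xi_i)+2\ell'(0)\,sN\,(i+o(1)),\qquad\|Q\|_{C^r}\le C .
\end{equation}

\textbf{Step 2: interpolation.} Let the given indices be $i_1<\dots<i_{r+2}$. Suppose that their values $\Delta_i$ all lie within $|s|\varrho^{-MN}$ of one another. By Lemma \ref{lem:upper}, $\Delta_{i_{r+2}}=O(Ns\xi_{i_{r+2}})$. Hence $\Delta_i/\xi_i=O(s)$ at the other $r+1$ indices. There \eqref{eq:exp} gives
\begin{equation}\label{eq:Qval}
Q(\xi_i)=-2\ell'(0)\,sN\,(i+o(1)).
\end{equation}

Interpolate $Q$ at $\xi_{i_1},\dots,\xi_{i_r}$ and evaluate at $\xi_{i_{r+1}}$. The ratios of successive nodes tend to zero. So the last Lagrange basis polynomial tends to $1$ at this point, and the others tend to $0$. The remainder is
\[
O(\xi_{i_1}\cdots\xi_{i_r})=O(\varrho^{-Nr(r+1)/2})=O(s).
\]
Thus $Q(\xi_{i_{r+1}})=Q(\xi_{i_r})+o(sN)$, contradicting \eqref{eq:Qval}.

Therefore $|\Delta_i-\Delta_{i'}|>|s|\varrho^{-MN}$ for two of the indices. By Lemma \ref{lem:upper}, replacing the continuation $o^\infty$ by $x$ changes this difference by $O(Ns\varrho^{-(M+2)N})$. The lemma follows.
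\end{proof}

\subsection{Proof of Theorem \ref{thm:scales}}

We may assume that $n$ is large. Let $L=\lceil\log^2n\rceil$, and approximate $\tau$ and $\tau_*$ by functions of $L$ letters. Up to $O(n\theta^L)$, the quantity $-\log r_{wv}$ becomes a sum $S(w)$ of functions of $L$ consecutive letters of $w$. All terms but the first and last are the truncated $\tau$. We define the last term arbitrarily when $w$ cannot be followed by $v$. Note that $\theta^L$ decays faster than every power of $n$.

Esseen's inequality bounds the mass of $\{S\in I\}$ by $C|I|$ times the integral of the modulus of the characteristic function over $[-1/|I|,1/|I|]$. So it suffices to prove
\begin{equation}\label{eq:char}
\Big|\sum_{|w|=n}\mu[w]e^{i\zeta S(w)}\Big|\le C_Kn^{-K}\qquad(n\le|\zeta|\le n^K).
\end{equation}

Cut the letters into blocks of length $2L$. For $1\le l\le l_*=\lfloor n/(2L)\rfloor-1$, let $S_l$ be the sum of the terms involving only the first $l$ blocks. For a word $w$ of $l<l_*$ blocks and a word $v'$ of length $L$, put
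\[
k_w(v')=\int e^{i\zeta(S_{l+1}-S_l)}\,\mathbf 1\{\text{block }l+1\text{ ends in }v'\}\,d\mu(\cdot\,|w).
\]

\textbf{Step 1: cancellation in one block.} We claim that
\begin{equation}\label{eq:gain}
\textstyle\sum_{v'}|k_w(v')|\le1-n^{-1/2}.
\end{equation}
The idea is to find groups of four continuations which carry a common measure and have different phases.

By Corollary \ref{cor:cond}(i) and (ii), there are distinct words $y^0,y^1$ of one fixed length, each of conditional probability at least $c$, such that $wy^0$ and $wy^1$ lie in the same class. Let $\mathcal V$ consist of the words in $\mathcal W(|\zeta|\log^2|\zeta|)$ that can follow them. These have length $\asymp\log|\zeta|$. For $b\in\mathcal V$, put
\[
m_b=\min_{a=0,1}\mu([b]\,|wy^a),\qquad\epsilon_b=\|\mu(\cdot\,|wy^0b)-\mu(\cdot\,|wy^1b)\|.
\]
Corollary \ref{cor:cond}(ii) and (iii) give $\sum_bm_b\ge1/2$ and $\sum_bm_b\epsilon_b\le|\zeta|^{-c}$.

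Let $r$ be a large fixed integer and $M=N_0(r+2)$. Let $N$ be least with $\varrho^{Nr(r+1)/2}\ge|\zeta|^2$. For large $n$, the words $x^i$ then have length at most $(C/r)\log|\zeta|$, where $C$ does not depend on $r$.

Extend each $b$ by a fixed number of letters to a word $\bar b$ that can be followed by $o$. At least $r+2$ of the words $wy^0\bar bx^i$ lie in one class. Extend $w$ arbitrarily to the left, and choose $i,i'$ among these indices by Lemma \ref{lem:lower}. Consider the four words
\[
y^0\bar bx^i,\qquad y^1\bar bx^i,\qquad y^0\bar bx^{i'},\qquad y^1\bar bx^{i'} .
\]
They have equal length, less than $L$. Their cylinders are disjoint, also for different $b$.

Restrict $\mu(\cdot\,|w)$ to each of the four cylinders and view the result as a measure on the continuation $x$. By Corollary \ref{cor:cond}(i) and (ii), the four measures have a common minorant of mass at least $c\,m_b(|\zeta|^{-C/r}-\epsilon_b)$. For large $r$, these masses sum to at least $c|\zeta|^{-C/r}$.

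For a common continuation $x$, the four sequences give the same $v'$. The alternating sum $\delta$ of their four phases $\zeta(S_{l+1}-S_l)$ equals $\zeta\Delta+O(|\zeta|L\theta^L)$. Lemmas \ref{lem:upper} and \ref{lem:lower} give $|\zeta|^{-C/r}\le|\delta|\le1$. Four unit complex numbers whose phases have alternating sum $\delta\in[-1,1]$ add up to at most $4-c\delta^2$ in modulus.

Use this bound on the common minorants and the triangle inequality elsewhere. We get $\sum_{v'}|k_w(v')|\le1-c|\zeta|^{-C/r}$. Since $|\zeta|\le n^K$, choosing $r$ large in terms of $K$ proves \eqref{eq:gain}.

\textbf{Step 2: iteration.} Let $g_l(v')$ be the sum of $\mu[w]e^{i\zeta S_l(w)}$ over the words of $l$ blocks ending in $v'$. Then $g_{l+1}=\sum_w\mu[w]e^{i\zeta S_l(w)}k_w$.

The integrand defining $k_w$ depends on $w$ only through its last $L$ letters. For each such suffix $v'$, choose a word $w(v')$ whose conditional law is closest to the measure in Corollary \ref{cor:cond}(iii). Replacing each $k_w$ by the corresponding $k_{w(v')}$ changes $g_{l+1}$ by $O(\theta^L)$ in $l^1$. Hence
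\[
\|g_{l+1}\|_1\le(1-n^{-1/2})\|g_l\|_1+C\theta^L .
\]
The same replacement bounds the left side of \eqref{eq:char} by $\|g_{l_*}\|_1+C\theta^L$. This is at most $C\exp(-c\sqrt n/L)+Cn\theta^L$, which proves \eqref{eq:char}. \qed

\section{A Criterion for Absolute Continuity}\label{sec:ac}

For $\alpha,s>0$, define a sum over all finite words by
\[
\mathcal Z_{\alpha,s}(t)=\sum_wu(w,t)\big(u(w,t)J(w)^\alpha\big)^s .
\]
Call a phase with address $t$ \emph{$\alpha$-regular} if $\mathcal Z_{\alpha,s}(\sigma^kt)\le C_0k^2$ for some $s,C_0$ and all $k\ge1$. Let $\psi$ be a Schwartz function with $\hat\psi=1$ on $[-1,1]$ and $\hat\psi=0$ outside $[-2,2]$. Put $\psi_j=2^j\psi(2^j\cdot)$ and $\chi_j=\psi_j-\psi_{j-1}$.

\begin{theorem}\label{thm:ac}
Suppose that $\omega_i$ is $\alpha_i$-regular for the coupling $\lambda_i$, where $0<\alpha_i<1$ and $\sum_i\alpha_i>1$. Then the spectral measure $\rho$ of $\delta_0$ for $H_{\boldsymbol\lambda,\boldsymbol\omega}$ satisfies $\|\chi_j*\rho\|_1\le Cj^{-2}$. In particular, $\rho$ is absolutely continuous. The constant depends on the phases only through their regularity constants.
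\end{theorem}

\begin{proof}
Let $R=j^K$, where $K\ge2$ is chosen at the end, and let $j$ be large. Constants may depend on $K$. Steps 1 and 2 treat one factor and one of its finitely many pieces.

\textbf{Step 1: decomposition.} Let $w\in\mathcal W(2^j/R)$, so that $k=|w|\asymp j$. Let $v$ be its suffix of length $\lfloor k/2\rfloor$, and put $a_w=\mu[w]$. Define
\[
\mathcal G_k=\{x:\ u(x|_n,\sigma^kt)\le j^{4/s}J(x|_n)^{-\alpha}\text{ for all }n\}.
\]
Theorem \ref{thm:local}(i) and regularity give $\tr\N_w(X\setminus\mathcal G_k)\le Cj^{-4}\mathcal Z_{\alpha,s}(\sigma^kt)\le Cj^{-2}$.

Choose one representative $w^*$ for each pair $(k,v)$, and let $\N_{k,v}=\N_{w^*}|_{\mathcal G_k}$. Let $\rho_w$ be the image of $(P_w\N_{k,v}P_w^T)_{11}$ under $x\mapsto E(wx)$. It is a positive measure of mass $O(a_w)$, carried by an interval of length $O(R2^{-j})$. By Theorem \ref{thm:local}(ii), on the piece,
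\begin{equation}\label{eq:dec}
\Big\|\M_{11}-\sum_w\rho_w\Big\|\le Cj^{-2}.
\end{equation}

\textbf{Step 2: Fourier decay on average over the cylinders.} We claim that
\begin{equation}\label{eq:four}
\sum_w\frac{|\hat\rho_w(\xi)|^2}{a_w}\le Cj^{2+4/s}R^{-\alpha}\qquad(2^{j-1}\le|\xi|\le2^{j+1}).
\end{equation}
Let $\Psi_{k,v}(y)$ be the squared Hilbert--Schmidt norm of $\int e^{-iy\gamma_{w^*}}d\N_{k,v}$. This function is even and uniformly Lipschitz. By (C4),
\[
|\hat\rho_w(\xi)|^2\le Ca_w^2\big(\Psi_{k,v}(\xi r_w)+R^{-1}\big),\qquad|\xi r_w|\asymp R .
\]
By (C3) and the definition of $\mathcal G_k$, the image $m$ of $\tr\N_{k,v}$ under $\gamma_{w^*}$ gives mass at most $Cj^{4/s}\epsilon^\alpha$ to each interval of length $\epsilon$. Inserting a smooth cutoff and expanding the square gives
\[
\int_{|y|\le CR}\Psi_{k,v}\,dy\le CR\iint\frac{dm(a)\,dm(a')}{(1+R|a-a'|)^2}\le Cj^{4/s}R^{1-\alpha}.
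\]

Divide the range of $\log r_w$ into intervals of length $R^{-2}$. On each, $\Psi_{k,v}(\xi r_w)$ varies by $O(1/R)$. Writing $w=w'v$, we have $a_w\le C\mu[w']\,u(v,\sigma^{|w'|}t)$. So Theorem \ref{thm:scales} bounds the total weight $a_w$ in each interval by $CjR^{-2}u(v,\sigma^{|w'|}t)$. For fixed $(k,v)$, it follows that
\[
\sum_wa_w\Psi_{k,v}(\xi r_w)\le Cj^{1+4/s}R^{-\alpha}u(v,\sigma^{k-|v|}t).
\]
Summing over $v$ by (U4), and over the $O(j)$ values of $k$, proves \eqref{eq:four}.

\textbf{Step 3: convolution.} Let $\mathbf w=(w_1,\dots,w_d)$ range over the cylinders of all pieces of the $d$ factors. Put $\rho_{\mathbf w}=\rho_{w_1}*\dots*\rho_{w_d}$ and $a_{\mathbf w}=\prod_ia_{w_i}$. By \eqref{eq:dec}, $\|\rho-\sum\rho_{\mathbf w}\|\le Cj^{-2}$. Each $\rho_{\mathbf w}$ is carried by an interval of length $O(R2^{-j})$, so
\[
\|\chi_j*\rho_{\mathbf w}\|_1\le C(R2^{-j})^{1/2}\|\chi_j*\rho_{\mathbf w}\|_2+CR^{-1}a_{\mathbf w}.
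\]
By the Cauchy--Schwarz inequality, Plancherel's theorem and \eqref{eq:four},
\[
\sum_{\mathbf w}\|\chi_j*\rho_{\mathbf w}\|_2\le C\Big(\int|\hat\chi_j|^2\prod_{i=1}^d\sum_{w_i}\frac{|\hat\rho_{w_i}|^2}{a_{w_i}}\,d\xi\Big)^{1/2}\le Cj^{K_0}\big(2^jR^{-\sum\alpha_i}\big)^{1/2}.
\]
Here $K_0=\sum_i(1+2/s_i)$ does not depend on $K$. Therefore
\[
\|\chi_j*\rho\|_1\le Cj^{K_0}R^{(1-\sum\alpha_i)/2}+Cj^{-2}.
\]
This is $O(j^{-2})$ if $K$ is large. So $\psi_j*\rho$ converges in $L^1$, and its limit is $\rho$.
\end{proof}

\section{The Two Thresholds}\label{sec:thresholds}

By (U1) and Theorem \ref{thm:local}, the measures $\mu_i=\mu_{\lambda_i,\omega_i}$ have no atoms. Neither does their convolution. To prove that the convolution is singular, it suffices to show that
\begin{equation}\label{eq:sing}
\limsup_{\epsilon\to0}\ \epsilon^{-1}\prod_i\mu_i([E_i-\epsilon,E_i+\epsilon])=\infty\qquad\text{for }\textstyle\prod_i\mu_i\text{-almost every }(E_i).
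\end{equation}
Indeed, the convolution then has infinite upper density at almost all of its points.

\subsection{Proof for almost every phase}

\begin{proposition}\label{prop:ae}
There is an ergodic invariant probability measure $\m$ on $Z$ with $\m[z]\asymp\phi^{-|z|}u(z)$. If $h(\m)$ is its entropy and $\bar\tau=\int\tau\,d\m$, then $D=(h(\m)-\log\phi)/\bar\tau$. For each $\alpha<D$, almost every phase is $\alpha$-regular.
\end{proposition}
\begin{proof}
Put $g(z)=\phi^{-|z|}u(z)$. Let $\m_0$ be the law of $(x,t)$ under $\mu_{\lambda,\omega}(dx)\mathbb P(d\omega)$ on a piece. By Theorem \ref{thm:local}, $\m_0[z]\asymp g(z)$ for words with the correct first letter.

By (U1) and (U3), $\m_0(\sigma^{-j}[z])\asymp g(z)$ for all $z$ and $j>L_0$. A normalised limit point $\m$ of the Ces\`aro averages of the shifts of $\m_0$ is therefore invariant, with $\m[z]\asymp g(z)$. Property (U3) also gives $\m([z]\cap\sigma^{-j}[z'])\ge c\,\m[z]\m[z']$ for $j\ge|z|+L_0$. This implies ergodicity.

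Since $\m_0\le C\m$, the theorems of Shannon--McMillan--Breiman and Birkhoff apply $\m_0$-almost everywhere. They give $-\log u/\log J\to(h(\m)-\log\phi)/\bar\tau$ along prefixes. By (C3) and Theorem \ref{thm:local}, this limit is the local dimension. It is the same for every piece, so it equals $D$.

Let $\alpha<D$ and $s=K/n$. By bounded convergence,
\[
\sum_{|z|=n}g(z)(u(z)J(z)^\alpha)^s\le C\int\big(u(z|_n)J(z|_n)^\alpha\big)^{K/n}d\m\longrightarrow Ce^{-K\bar\tau(D-\alpha)}.
\]
Choose $K$ and then $n$ so that the left side is less than one. By submultiplicativity, the same sum over words of all lengths converges. Hence $\int\mathcal Z_{\alpha,s}(\sigma^kt)\,d\mathbb P$ is bounded in $k$. The Borel--Cantelli lemma gives regularity.
\end{proof}

If $\sum D(\lambda_i)>1$, Theorem \ref{thm:ac} now applies to almost every $\boldsymbol\omega$ and all its translates. This proves the first half of Theorem \ref{thm:main}(i).

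\begin{proof}[Proof of the second half of Theorem \ref{thm:main}(i)]
For each factor put $f(z)=\log u(z)+D\log J(z)$. Adding a letter changes $f$ by $O(1)$. Take independent sequences $z^i$ with laws $\m_i$, and let $z^i(n)$ be the shortest prefix with $J\ge e^n$. We show that $F(n)=\sum_if_i(z^i(n))$ is almost surely unbounded above. When $\sum D(\lambda_i)\le1$, this implies \eqref{eq:sing} by Theorem \ref{thm:local}.

\textbf{Step 1: $f$ is unbounded above.} Let $\varphi(z)=\log\m(z_0\,|\,\sigma z)+\log\phi+D\tau(z)$. This function is integrable with mean zero. By (U1), $\m(z|_n\,|\,\sigma^nz)\le C\m[z|_n]$. So its Birkhoff sums satisfy
\begin{equation}\label{eq:birk}
\varphi_n(z)\le f(z|_n)+C\quad\text{almost everywhere.}
\end{equation}
Suppose that $f$ is bounded above. Then $g=\sup_{n\ge0}\varphi_n$ is bounded and $g\ge\varphi+g\circ\sigma$. Integration forces equality, so the sums $\varphi_n$ are uniformly bounded. Every cylinder has positive measure, so \eqref{eq:birk} bounds $f$ below on all words.

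Thus $u\asymp J^{-D}$, and (U2) gives $J(w)^D\asymp\phi^{|w|}$. All periodic orbits then have the same Lyapunov exponent. This contradicts \eqref{eq:mult}.

\textbf{Step 2: recurrence.} Consider the product of the $d$ suspension semiflows with roofs $\tau_i$. Add up the values of the $\varphi_i$ at all roof crossings before time $n$. These totals are Birkhoff sums of an integrable function for the time-one map. They are $o(n)$ almost surely, so the function has mean zero on almost every ergodic component.

By Atkinson's theorem \cite{At}, such sums return infinitely often to every neighbourhood of zero. With \eqref{eq:birk}, this gives $\limsup F(n)>-\infty$ almost surely.

\textbf{Step 3: large values.} For each factor, repeat a word with sufficiently large $f_i$, using the connecting words of (U3). This gives a sequence $y^i$ along whose prefixes $f_i\to\infty$.

Given $K$, take $n_0$ large. Conditionally on the words $z^i(n)$, there is probability at least $c(K)>0$ that each continues with a connecting word from (U3) followed by $y^i(n_0)$. In that event $F(n+n_0)\ge F(n)+2K$. By the conditional Borel--Cantelli lemma, if $F(n)\ge-K$ infinitely often, then almost surely $F(n)\ge K$ infinitely often. Let $K\to\infty$.
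\end{proof}

\subsection{Proof for every phase}

Let $D_*$ be the supremum of those $\alpha$ for which $\sup_t\mathcal Z_{\alpha,s}(t)<\infty$ for some $s>0$. By (U1) and (U4), $D_*>0$. Finiteness of $\mathcal Z_{\alpha,s}(t)$ implies $\mu[x|_n]=O(J(x|_n)^{-\alpha})$ for $\mu$-almost every $x$. Hence $D_*\le\uD$.

\begin{proposition}\label{prop:bad}
Let $d\ge1$ and $\alpha_i>D_*(\lambda_i)$. There are phases $\omega_i$ and scales $\epsilon_n\to0$ such that, for $\prod_i\mu_i$-almost every $(E_i)$ and infinitely many $n$,
\[
\mu_i([E_i-\epsilon_n,E_i+\epsilon_n])\ge\epsilon_n^{\alpha_i+o(1)}\qquad(1\le i\le d).
\]
\end{proposition}
\begin{proof}
\textbf{Step 1.} For one factor, let $\delta(R,t)$ be the sum of $u(w,t)$ over those $w\in\mathcal W(R)$ with $u(w,t)>J(w)^{-\alpha}$. We claim that $\liminf_{R\to\infty}\sup_t\delta(R,t)>0$.

Take $D_*<\alpha'<\alpha$ and $s=K/\log R$. By (U1) and (U4), for large $R$,
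\[
\sum_{w\in\mathcal W(R)}u(w,t)\big(u(w,t)J(w)^{\alpha'}\big)^s\le Ce^{-K(\alpha-\alpha')}+Ce^{K\alpha'}\delta(R,t).
\]
If the claim failed, we could make this less than $1/2$ for all $t$. Every word is a concatenation of words from $\mathcal W(R)$ and a remainder of bounded length. Submultiplicativity would then bound $\mathcal Z_{\alpha',s}$ uniformly, contradicting $\alpha'>D_*$.

\textbf{Step 2.} Choose $R_n$ growing so fast that $\sum_{l<n}\log R_l=o(\log R_n)$. For each factor and each $n$, choose an address with $\delta(R_n,t)\ge c$, and truncate it at the greatest length in $\mathcal W(R_n)$. Join these strings by independent, uniformly random, admissible connecting strings of length $L_0$. Choose a phase $\omega_i$ measurably with the resulting address, and sample $E_i$ from the normalisation of $\mu_i$. Do this independently for the different factors.

Condition on the address and itinerary up to the end of the $(n-1)$th string. By Theorem \ref{thm:local}(i) and (U3), with probability at least $c$ the itinerary continues with a connecting word and then one of the words counted in $\delta(R_n,t)$. The resulting cylinder has diameter $O(1/R_n)$ and mass at least $R_n^{-\alpha_i-o(1)}$.

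By the conditional Borel--Cantelli lemma, this almost surely happens in all factors at once for infinitely many $n$. Fix a typical choice of the connecting strings and put $\epsilon_n=C/R_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Proposition \ref{prop:bad} with $d=1$ gives $\uD=D_*$. So for $\alpha<\uD$, all phases are $\alpha$-regular with the same constants. Theorem \ref{thm:ac}, applied to all translates, proves the first assertion.

If $\sum\uD(\lambda_i)<1$, Proposition \ref{prop:bad} gives one $\boldsymbol\omega$ satisfying \eqref{eq:sing}. For a strongly continuous family of self-adjoint operators over a complete metric space, the parameters with no absolutely continuous spectrum form a $G_\delta$ set \cite{Si}. Here that set is non-empty and translation invariant. It is therefore dense, by minimality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:comp}]
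Theorem \ref{thm:ac} gives $\|\rho_{\boldsymbol\omega}-\psi_j*\rho_{\boldsymbol\omega}\|_1\le C/j$ uniformly in $\boldsymbol\omega$. Convolution with the Poisson kernel of width $\epsilon$ is a contraction of $L^1$, and it changes $\psi_j$ by at most $C(2^j\epsilon)^{1/2}$. Taking $2^j\asymp\epsilon^{-1/2}$ proves the estimate.

The smoothed density has explicit Lipschitz and tail bounds. Since the matrix is sparse, its values can be computed with error control by \cite[Theorem 2.1]{Col}. Interpolation on a finite grid therefore achieves any prescribed $L^1$ accuracy.
\end{proof}

\section{The Weak Coupling Limit}\label{sec:weak}

We now prove Theorem \ref{thm:main}(iii). We have seen that $\uD>0$. Also $D\le\dim_H\Sigma<1$, and $\dim_H\Sigma\to0$ as $\lambda\to\infty$ \cite{DEGT}. The limit $\lambda\to0$ follows from the next result.

\begin{proposition}\label{prop:weak}
Let $\delta>0$. For all sufficiently small $\lambda$, there is $C=C(\lambda)$ such that
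\[
u(w,t)\le C\phi^{-(1-\delta)|w|}\quad\text{for all }w,t,\qquad\quad\sum_{|w|=n}J(w)\le C\phi^{(2+\delta)n}\quad\text{for all }n.
\]
\end{proposition}

Indeed, for $\alpha<1$, H\"older's inequality gives $\sum_{|w|=n}J(w)^\alpha\le C\phi^{(1+\alpha+\delta)n}$. Hence $\mathcal Z_{\alpha,1}(t)\le C\sum_n\phi^{(\alpha-1+3\delta)n}$, and $\uD\ge1-3\delta$.

\begin{proof}
Every point of $\Lambda$ is a limit of points $p_k(E)$ with $E\in\Sigma$, so its coordinates are bounded by $1+\lambda/2$. As $\lambda\to0$, the sets $\Lambda$ therefore accumulate only on
\[
\mathbb S=\mathcal S_0\cap[-1,1]^3=\{(\cos(a+b),\cos a,\cos b):a,b\in\mathbb R\}.
\]
On $\mathbb S$, the map $T$ is a factor of the toral automorphism $(a,b)\mapsto(a+b,a)$. The factor map is a local diffeomorphism except over the four singular points, where $\sin a=\sin b=0$. These points are fixed by $T^6$.

\textbf{Step 1: the second inequality.} By the variational principle, the exponential growth rate of $\sum J(w)$ is the supremum of $h(m)+\chi(m)$ over invariant measures $m$ on $\Lambda$. Here $\chi$ is the top Lyapunov exponent of $DT$ on $\mathbb R^3$, which is upper semicontinuous in $m$. Entropy is upper semicontinuous for $C^\infty$ maps of compact manifolds \cite{Ne}. This applies after extending $T$ from a large ball to the three-sphere.

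So it suffices to show $h+\chi\le2\log\phi$ for ergodic measures on $\mathbb S$. On the singular points, $h=0$ and $\chi=2\log\phi$: the eigenvalues of $DT(1,1,1)$ are $\phi^{\pm2}$ and $-1$, and the other three points differ by sign changes. Any other ergodic measure has $h\le\log\phi$. By recurrence, its exponents tangent to $\mathbb S$ are $\pm\log\phi$, and the third is zero since $|\det DT|=1$. This proves the second inequality.

\textbf{Step 2: a continuous majorant for $u$.} By the Cayley--Hamilton identities, $v(A,B)$ is a combination of $I,A,B,AB$ whose coefficient vector $c_v(p)\in\mathbb R^4$ is polynomial in the trace coordinates $p$. For $n\ge6$, let $\mathcal P_n$ be the set of words $v'$ such that $v'\la$ is a prefix of $\sub^n\la$. Let $C_n(p)$ be the least constant such that
\begin{equation}\label{eq:remez}
\langle e,c_v(p)\rangle^2\le C_n(p)\sum_{v'\in\mathcal P_n}\langle e,c_{v'}(p)\rangle^2
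\end{equation}
for all $e\in\mathbb R^4$ and all proper prefixes $v$ of $\sub^n\la$.

The four words used for $\iota=\la$ in Lemma \ref{lem:span} give $I,A',B',A'B'$ for another generating pair of the free group. So $I,A,B,AB$ are polynomial combinations of them, and their coefficient vectors form a basis at every $p$. Thus $C_n$ is positive and continuous on $\mathbb R^3$.

A proper prefix of $\sub^{n+n'}\la$ has the form $(\sub^nv_2)v_1$. Applying \eqref{eq:remez} to $v_2$ and then to $v_1$ gives $C_{n+n'}(p)\le C_n(p)C_{n'}(T^np)$ on each $\mathcal S_\lambda$, and on $\mathbb S$ by continuity. Applying \eqref{eq:remez} to the entries of \eqref{eq:prefix} and using (U2) gives
\[
u(w,t)\le C(\lambda)\,C_{|w|}(p)\qquad\text{for }p\in\Lambda\text{ with itinerary in }[w].
\]
It therefore suffices to find one $n$ with $\max_{\mathbb S}C_n<\phi^{-(1-\delta)n}$. This bound persists on $\Lambda$ for small $\lambda$ and can be iterated.

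For a continuous subadditive sequence over a compact system, the uniform growth rate is the supremum of the growth rates for ergodic measures \cite{Sc}. We apply this to $T^6$ on $\mathbb S$. It remains to show that $C_n(p)\le\phi^{-n}e^{o(n)}$ almost everywhere for each ergodic measure.

\textbf{Step 3: measures not charging the singular points.} Let $\mathcal A$ be the four-dimensional real algebra of complex matrices $\left(\begin{smallmatrix}z&y\\0&\bar z\end{smallmatrix}\right)$. Realise a non-singular point $p\in\mathbb S$ by non-commuting $A,B\in\mathcal A$ with $z=e^{ia}$ and $z=e^{ib}$. They generate $\mathcal A$, so $I,A,B,AB$ form a basis of it.

Iterate $(A,B)\mapsto(BA,A)$, and let $z_n,y_n$ be the entries of the first matrix after $n$ steps. Then
\[
z_{n+1}=z_{n-1}z_n,\qquad y_{n+1}=z_{n-1}y_n+\bar z_ny_{n-1}.
\]
The linear recursion for $(y_n,y_{n-1})$ has bounded coefficients and determinant of modulus one. It has the particular solution $(\operatorname{Im}z_n,\operatorname{Im}z_{n-1})$, whose norm $d_n$ is a positive function of $T^np$. The increments of $\log d_n$ are bounded. So the ergodic theorem and recurrence give $\log d_n=o(n)$ almost everywhere.

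In orthonormal frames adapted to this solution, the recursion is triangular, with diagonal moduli $(d_{n+1}/d_n)^{\pm1}$. Hence $|y_n|\le e^{o(n)}$.

For a proper prefix $v$ of $\sub^n\la$, the matrix $v(A,B)$ is a product of at most $n$ of these triangular matrices. Their diagonal entries are unimodular, so $\|v(A,B)^{\pm1}\|\le e^{o(n)}$. The left side of \eqref{eq:remez} is thus at most $e^{o(n)}|e|^2$.

The word $\sub^n\la$ contains at least $c\phi^n$ disjoint copies of $\sub^6\la$. If a copy follows the prefix $v$, it contributes to the right side the matrices $v'(A,B)v(A,B)$ with $v'\in\mathcal P_6$. The $v'(A,B)$ span $\mathcal A$, so each copy contributes at least $e^{-o(n)}|e|^2$. This gives the required bound.

\textbf{Step 4: the singular points.} Changing the signs of $A$ and $B$ does not affect $C_n$, so take $p=(1,1,1)$. Put $F=A-I$ and $F'=B-I$. The Cayley--Hamilton relations become $F^2=F'^2=FF'+F'F=0$. In the four-dimensional algebra that they define, the prefix of length $j$ equals
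\[
I+(j-b_j)F+b_jF'+s_jF'F,\qquad s_j=(j-1)b_j-2\sum_{i<j}b_i .
\]
Here $b_j=\lfloor(j+1)\phi^{-2}\rfloor$ counts the letters $\lb$. The coefficient $s_j$ is the number of pairs of positions reading $\la,\lb$ minus the number reading $\lb,\la$.

Let $y_j$ be the fractional part of $(j+1)\phi^{-2}$, and put $N=|\sub^n\la|$. Substitution gives
\[
s_j=-(j+1)\phi^{-2}-(j-1)y_j+2\sum_{i<j}y_i,\qquad\sum_{i<j}y_i=j/2+o(j).
\]
So, as functions of $j<N$, the expressions $\langle e,c_v(p)\rangle$ are spanned by
\[
1,\qquad j/N,\qquad y_j,\qquad(j/N)y_j+o(1),
\]
where the error is uniform as $N\to\infty$.

The prefix lies in $\mathcal P_n$ exactly when $y_j<1-\phi^{-2}$. The corresponding points $(j/N,y_j)$ equidistribute in a rectangle, on which $1,x,y,xy$ are linearly independent. Hence the supremum of any function in this span is at most a constant times its root mean square over $\mathcal P_n$. Thus $C_n(p)\le C/N\le C\phi^{-n}$, which completes the proof.
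\end{proof}

\appendix
\section{The Birkhoff Invariant of the Period-Two Orbit}\label{app}\label{append:name}

We prove \eqref{eq:normal}. Along an orbit in $\mathcal S_\lambda$, the full traces satisfy
\[
X_{n+1}+X_{n-2}=X_nX_{n-1},\qquad X_{n+1}X_{n-2}=X_n^2+X_{n-1}^2-4-\lambda^2 .
\]
There are real solutions alternating between values $f_0$ and $g_0$, given by
\[
f_0+g_0=f_0g_0=m,\qquad m^2-3m-4=\lambda^2 .
\]
The $3\times3$ matrix $DT^2$ has trace $2m$ and eigenvalues $1,\varrho,\varrho^{-1}$ there. So the two roots $m$ give two orbits with
\begin{equation}\label{eq:mult}
\varrho+\varrho^{-1}=2m-1=2\pm\sqrt{25+4\lambda^2}.
\end{equation}

Take the root $m>4$, for which $\varrho>1$. By Moser's theorem \cite{Mo}, an analytic area-preserving map is analytically conjugate, near a saddle with positive eigenvalues, to a map of the form $(\xi e^{\ell(\xi\eta)},\eta e^{-\ell(\xi\eta)})$. It remains to compute $\ell'(0)$.

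Put $e=\xi\eta$ and $z=\exp(\ell(e)/4)$, and write $f^{[j]}(\xi,\eta)=f(z^j\xi,z^{-j}\eta)$. There are analytic functions $f,g$ with $X_{2n}=f^{[4n]}$ and $X_{2n+1}=g^{[4n+2]}$. The trace relations become
\begin{equation}\label{eq:fg}
g^{[3]}+f^{[-3]}=f^{[1]}g^{[-1]},\qquad g^{[3]}f^{[-3]}=(f^{[1]})^2+(g^{[-1]})^2-4-\lambda^2,
\end{equation}
and they also hold with $z$ replaced by $1/z$. At $e=0$, the number $k=z^2+z^{-2}$ satisfies
\[
k^2=2m+1=(1+f_0)(1+g_0),\qquad z^6+z^{-6}=(2m-2)k,\qquad z^6-z^{-6}=2m(z^2-z^{-2}).
\]

The coefficients of $\xi$ in the first relation give $kg_1=(1+g_0)f_1$, and the same holds for those of $\eta$. After rescaling the coordinates, we may therefore write
\[
f=f_0+f_1(\xi+\eta)+f_2\xi^2+f_3\xi\eta+\cdots,\qquad g=g_0+g_1(\xi+\eta)+g_2\xi^2+g_3\xi\eta+\cdots,
\]
with $f_1^2=1+f_0$, $g_1^2=1+g_0$ and $f_1g_1=k$.

The coefficient of $\xi^2$ in the first relation gives $g_2z^6+f_2z^{-6}=g_0f_2z^2+f_0g_2z^{-2}+k$. Adding and subtracting the version with $1/z$, we find
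\[
f_2=\frac{2m+f_0}{2m(2m-3)},\qquad g_2=\frac{2m+g_0}{2m(2m-3)},
\]
and hence
\begin{equation}\label{eq:second}
(1+g_0)f_0f_2+(1+f_0)g_0g_2=\frac{4m-1}{2m-3}.
\end{equation}
The coefficients of $\xi\eta$ in the two relations \eqref{eq:fg} give
\[
(g_0-1)f_3+(f_0-1)g_3=-(2m+1),\qquad(2f_0-g_0)f_3+(2g_0-f_0)g_3=4m^2-4m-6 .
\]
Multiply these by $2m+3$ and $2$ respectively and add. This yields
\begin{equation}\label{eq:third}
(1+g_0)f_3+(1+f_0)g_3=\frac{4m^2-16m-15}{2m-3}.
\end{equation}

Finally, collect the terms of $f$ and $g$ of the form $\tilde f(e)\xi$ and $\tilde g(e)\xi$. Modulo $e^2$, the first relation gives
\[
\tilde g\,\big[(1-f_2e)z^3-(f_0+f_3e)z^{-1}\big]=\tilde f\,\big[(g_0+g_3e)z-(1-g_2e)z^{-3}\big],
\]
and the same with $1/z$. The determinant of this pair of equations must vanish. Dividing it by $z^2-z^{-2}$ gives
\[
z^4+z^{-4}+2=\Big(1+\frac{f_0+f_3e}{1-f_2e}\Big)\Big(1+\frac{g_0+g_3e}{1-g_2e}\Big)+O(e^2).
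\]
The coefficient of $e$ on the right is the sum of \eqref{eq:second} and \eqref{eq:third}, namely $4(m^2-3m-4)/(2m-3)$. We conclude that
\[
2\cosh\ell(e)=2m-1+\frac{4\lambda^2}{\sqrt{25+4\lambda^2}}\,e+O(e^2).
\]
Thus $\ell'(0)\ne0$ for every $\lambda>0$.\footnote{We do not use the weak-coupling expansion in \cite{Le}, whose order in $\lambda$ differs from ours. The factor $\lambda^2$ here is consistent with $T$ being a factor of a linear map at $\lambda=0$.} \qed

\end{document}
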